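\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,array}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\MPG}{\textsc{MeanPayoff}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\pbDef}[4]{\begin{center}\fbox{\begin{minipage}{0.94\textwidth}
#1\\[4pt]\begin{tabular}{l p{0.8\textwidth}}Input: & #2\\ #3: & #4\end{tabular}
\end{minipage}}\end{center}}

\title{Hardness of Computing Pareto-Efficient and\\ Approximately Envy-Free Allocations of Indivisible Goods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of computing an allocation of indivisible goods that is both Pareto-efficient (PE) and envy-free up to one item (EF1), for agents with additive utilities. Such an allocation always exists and can be found in pseudopolynomial time. Whether polynomial time suffices is a central open question in fair division. We prove that the problem is at least as hard as solving mean-payoff games, and hence parity games. The result concerns ordinary Pareto-efficiency, where an allocation is compared only with other integral allocations and need not be supported by prices. It holds even if envy is measured up to any fixed number of items, a small constant multiplicative error in fairness is allowed, and all agents have almost identical positive utilities. We obtain the same result for equitability up to one item (EQ1). In contrast, PE and proportionality up to one item are known to be attainable in strongly polynomial time.
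\end{abstract}

\section{Introduction}

A procedure for dividing an estate, assigning course seats or distributing donations is usually expected to be both fair and efficient. When the goods are indivisible, the standard fairness requirement is \emph{envy-freeness up to one item (EF1)}: any envy disappears once a suitable item is taken out of the envied bundle \cite{LMMS04,Bud11}. Fairness in this sense is easy to achieve, and so is efficiency. The difficulty is to achieve them together.

Aziz, Huang, Mattei and Segal-Halevi \cite{AHMS23} studied this combination for a strong notion of efficiency, namely maximizing the sum of utilities. A fair allocation that is efficient in this sense may not exist, and they showed that deciding its existence is NP-hard. They also pointed out that the complexity is unknown for the more basic notion of \emph{Pareto-efficiency (PE)}. Here existence is not an issue. An allocation that is PE and EF1 always exists for additive utilities \cite{CKMPSW19}, and one can be computed in pseudopolynomial time \cite{BKV18}. The question of a polynomial-time algorithm has been open for a decade and is among the main problems in the survey \cite{AABFLMVW23}.

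There are two obstacles to proving hardness. First, every instance has a solution, so a reduction must extract information from whichever solution it is given. Second, an allocation may be PE merely because indivisibility blocks every profitable trade. Such an allocation need not have supporting prices, and recognizing PE allocations is coNP-complete \cite{KBKZ09}. In particular, a lower bound for finding market equilibria, or allocations that are efficient against fractional trades, would not imply a lower bound for PE.

\smallskip
\textbf{Contributions.}
We show that computing a PE and EF1 allocation is at least as hard as deciding the winner of a \emph{mean-payoff game} (Theorem~\ref{thm:main}). These games have been studied since the 1970s and include parity games. They can be solved in pseudopolynomial time, but to our knowledge no polynomial-time algorithm is known. Our theorem is a reduction from this problem; it does not assert NP-hardness.

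The hardness does not depend on the exact fairness requirement. It persists if any fixed number $k$ of items may be removed from the envied bundle, and if, in addition, a small constant fraction of the remaining value may be ignored. It also holds for equitability in place of envy-freeness. Table~\ref{tab:summary} compares these results with the known algorithms. In particular, the problem is easy when one item may also be \emph{added} to the envious agent's bundle, but stays hard when further items may be \emph{removed} from the envied one.

The main idea is to encode the game twice. One encoding is a network of agents whose potentials should satisfy the max--min equations of the game. The other is an instance of an NP-hard packing problem, copies of which are placed in the links of the network. We cannot prevent a fair and efficient allocation from violating the equations. We prove that it can do so only by solving the packing instance optimally. In both cases it reveals the winner.

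\begin{table}[ht]
\centering\small
\begin{tabular}{lll}
\toprule
\textbf{Efficiency} & \textbf{Fairness} & \textbf{Complexity (arbitrary $n$)}\\
\midrule
PE & PROP1 and EF$^1_1$ & strongly polynomial \cite{BK19}\\
PE up to a factor $1+\epsilon$ & $(1-\epsilon)$-EF1 & polynomial in the input and $1/\epsilon$ \cite{BKV18}\\
\midrule
PE & EF1 & \MPG-hard (Cor.~\ref{cor:ef1}); pseudo-poly.\ \cite{BKV18}\\
PE & $(1-\kappa/k^2)$-EF$k$ & \MPG-hard (Th.~\ref{thm:main})\\
PE & EQ1, positive utilities & \MPG-hard (Rem.~\ref{rem:eq}); pseudo-poly.\ \cite{FSVX19}\\
\bottomrule
\end{tabular}
\caption{Complexity of computing fair and efficient allocations for additive utilities. Here $k\ge1$ is any fixed integer and $\kappa>0$ is an absolute constant.}
\label{tab:summary}
\end{table}

\section{Setting}\label{sec:setting}

An instance has a set $N$ of $n$ agents, a set $O$ of items, and a nonnegative rational utility $u_i(o)$, written in binary, for each agent $i$ and item $o$. For any function $f$ on items we write $f(S)=\sum_{o\in S}f(o)$; in particular, utilities are additive. An \emph{allocation} $p$ partitions $O$ into bundles $p(i)$, $i\in N$.

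\subsection{Fairness}
For $0<\alpha\le1$ and an integer $k\ge1$, we say that $p$ is:
\begin{itemize}
\item \emph{$\alpha$-EF$k$} if for all $i,j\in N$ there is $O'\subseteq p(j)$ with $|O'|\le k$ and $u_i(p(i))\ge\alpha\, u_i(p(j)\setminus O')$;
\item \emph{$\alpha$-EQ$k$} if for all $i,j\in N$ there is $O'\subseteq p(j)$ with $|O'|\le k$ and $u_i(p(i))\ge\alpha\, u_j(p(j)\setminus O')$.
\end{itemize}
We omit $\alpha$ when it equals $1$. Two further notions appear only for comparison. An allocation is \emph{PROP1} if each agent $i$ reaches $u_i(O)/n$ after adding at most one item to her bundle. It is \emph{EF$^1_1$} if any envy disappears after adding at most one item to the envious agent's bundle and removing at most one from the envied bundle.

\subsection{Efficiency}
An allocation is \emph{Pareto-efficient (PE)} if no other allocation gives every agent at least as much utility and some agent strictly more. We study the following search problem, which always has a solution \cite{CKMPSW19}.

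\pbDef{\textsc{ComputePEandEF}$(\alpha,k)$}{An instance $(N,O,u)$.}{Output}{An allocation that is PE and $\alpha$-EF$k$.}

\subsection{Mean-payoff games}
A \emph{game} is a directed graph $(X,E)$ in which every vertex has an outgoing arc and belongs to one of two players, Max and Min. Each arc $e$ has an integer weight $w(e)$, written in binary, and there is a start vertex $v_0$. The owner of the current vertex chooses the next arc, forever. Max wins if the lower limit of the average weight is nonnegative, and Min wins otherwise.

A \emph{positional strategy} keeps one outgoing arc at each vertex of a player and deletes the others. By the theorem of Ehrenfeucht and Mycielski \cite{EM79}, exactly one of the following holds, and it determines the winner:
\begin{itemize}
\item Max has a positional strategy under which every cycle reachable from $v_0$ has weight $\ge0$;
\item Min has a positional strategy under which every cycle reachable from $v_0$ has weight $<0$.
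\end{itemize}

\pbDef{\MPG}{A game $(X,E,w,v_0)$.}{Question}{Does Max win?}

This problem is in NP and in coNP \cite{ZP96}, and parity games reduce to it \cite{Jur98}. We assume that every vertex has exactly two outgoing arcs, possibly parallel. Indeed, a single arc can be duplicated, and a vertex with more than two arcs can be replaced by a chain of vertices of the same player joined by arcs of weight $0$. Neither change affects which of the two alternatives holds.

\section{Related work}

Caragiannis et al.\ \cite{CKMPSW19} proved that maximizing the Nash welfare yields a PE and EF1 allocation. That maximization is NP-hard, but this says nothing about finding an arbitrary PE and EF1 allocation. Barman, Krishnamurthy and Vaish \cite{BKV18} gave a market-based pseudopolynomial algorithm, which becomes polynomial when both fairness and efficiency are relaxed by a factor $1+\epsilon$. Our result shows that relaxing fairness alone is not enough, unless \MPG{} is in P.

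Exact polynomial-time algorithms are known for a fixed number of agents \cite{Mah25} and for a fixed number of distinct values per agent \cite{GM24}. Cookson, Shah and Verma \cite{CSV26} give a recent account of the computational question. Barman and Krishnamurthy \cite{BK19} round a market equilibrium to obtain a PE, PROP1 and EF$^1_1$ allocation in strongly polynomial time. Freeman et al.\ \cite{FSVX19} compute a PE and EQ1 allocation in pseudopolynomial time when all utilities are positive.

Earlier hardness results address other tasks. Some concern maximizing welfare subject to fairness \cite{AHMS23,BLLST22}. Others concern deciding the existence of allocations that are not guaranteed to exist, such as PE and envy-free ones \cite{KBKZ09,BT26}. Tr\"obst and Vazirani \cite{TV24} prove PPAD-hardness of finding envy-free and efficient lotteries in matching markets. For submodular utilities, PE and EF1 may be incompatible \cite{MS26}.

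Our proof uses several known ingredients. The packing instance in Lemma~\ref{lem:packing} is the one of Lenstra, Shmoys and Tardos \cite{LST90}, combined with a gap theorem of Petrank \cite{Pet94}. Describing mean-payoff games by potentials and max--min equations is classical \cite{GKK88,AGG12}. Our common item sizes play the role that prices play in \cite{BKV18}. The new ingredients are the way of turning PE into cost minimization (Section~\ref{sec:cost}) and the use of a hard packing instance to enforce the equations (Section~\ref{sec:main}).

\section{PE and Minimum-Cost Assignments}\label{sec:cost}

A \emph{sized instance} has a set $N$ of $n\ge2$ agents and a nonempty set $G$ of items. Each item has a positive integer \emph{size} $s(o)$, and each agent has an integer \emph{cost} $c_i(o)\in[0,C]$ for it, where $C\ge1$ is an integer. Items of size $1$ are \emph{unit items}. An \emph{assignment} $a$ partitions $G$ among the agents. The \emph{load} of $i$ is $s(a(i))$, and the cost of $a$ is $\sum_i c_i(a(i))$. We call $a$ \emph{cheapest} if no assignment that gives every agent the same load as $a$ has a smaller cost.

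We turn a sized instance into an allocation instance in which agents can share any saving in cost. Let $D=nC|G|$, and let $L$ be the least positive integer with $2^L\ge 2^{n+3}LD^2$. Put $\epsilon=2^{-L}$ and $\eta=2D\epsilon$. Then $L=O(n+\log D)$ and
\begin{equation}\label{eq:small}
\epsilon D<\eta,\qquad L\eta(D+1)\le 2^{-n-1}.
\end{equation}
The set $O$ consists of $G$ and some \emph{coins}. For each agent and each \emph{level} $t\in\{1,\dots,L\}$ there are $2n$ coins marked with her name. The utilities are as follows.
\begin{center}
\begin{tabular}{c|ccc}
\hline
Items: & $o\in G$ & level-$t$ coin marked $i$ & any other level-$t$ coin\\
\hline
Agent $i$: & $s(o)-\epsilon n\,c_i(o)$ & $2^{-t}$ & $2^{-t}(1-t\eta)$\\
\hline
\end{tabular}
\end{center}
By \eqref{eq:small}, all utilities are positive, and any two agents' utilities for the same item are within a factor $1+2^{-n}$. We give coins size $0$. Then every bundle $S$ satisfies
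\begin{equation}\label{eq:size}
s(S)-1\le u_i(S)\le s(S)+2n^2 .
\end{equation}

\begin{lemma}\label{lem:coins}
Let $p$ be a PE allocation, let $a$ be its restriction to $G$, and let $U$ be the set of agents who hold a unit item. Let $a'$ be an assignment with the same loads as $a$, and put $d_i=c_i(a(i))-c_i(a'(i))$. Then
\[
\sum_{i\in U}\max(d_i,0)\le\sum_{j\in N}\max(-d_j,0).
\]
In particular, if $U=N$ then $a$ is cheapest.
\end{lemma}

\begin{proof}
We first show, by induction on $t$, that each $i\in U$ holds at least $n$ level-$t$ coins marked $i$. If $t=1$, let $o$ be a unit item that she holds. If $t>1$, let $o$ be a level-$(t-1)$ coin marked $i$ that she holds. In both cases
\[
u_i(o)\le 2^{-(t-1)},\qquad u_j(o)>2^{-(t-1)}(1-t\eta)\quad\text{for all }j\ne i;
\]
for $t=1$ this uses $\epsilon nC<\eta$. If some $j\neq i$ held two level-$t$ coins marked $i$, exchanging them for $o$ would not hurt $i$ and would strictly benefit $j$. Hence the other agents hold at most $n-1$ of these $2n$ coins, as required.

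Now suppose that the inequality in the lemma fails. Since both sides are integers, it fails by at least $1$. Give each $i\in U$ with $d_i>0$ a supply of $nd_i$, and each $j$ with $d_j<0$ a demand of $n|d_j|+1$. The total supply is at least the total demand. So there are nonnegative integers $f_{ij}$ that meet all demands and respect all supplies. As $f_{ij}\le D<2^L$, the amount $\epsilon f_{ij}$ is a sum of distinct numbers $2^{-t}$ with $1\le t\le L$. By the first paragraph, $i$ can pay all her amounts $\epsilon f_{ij}$ using coins marked $i$.

Replace $a$ by $a'$ and make these payments. An agent with $d_i\ge0$ gains $\epsilon nd_i$ and pays at most that much. The utility of an agent with $d_j<0$ changes by at least
\[
\epsilon\big((1-L\eta)(n|d_j|+1)-n|d_j|\big)\ \ge\ \epsilon\big(1-L\eta(D+1)\big)\ >\ 0 .
\]
If there is no such agent, then no payment is made and some agent with $d_i>0$ gains strictly. In both cases $p$ is not PE, a contradiction.
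\end{proof}

\section{PE and EF$k$}\label{sec:main}

\begin{theorem}\label{thm:main}
There is an absolute constant $\kappa>0$ such that, for every fixed $k\ge1$, \MPG{} reduces in polynomial time to a single instance of \textsc{ComputePEandEF}$(1-\kappa/k^2,k)$. In this instance all utilities are positive, and any two agents' utilities for the same item are within a factor $1+2^{-n}$.
\end{theorem}

We outline the proof first. We build a sized instance and apply the construction of Section~\ref{sec:cost}. Fairness makes all loads roughly equal, and efficiency makes the assignment cheapest. As in a minimum-cost flow, this gives a potential to each \emph{hub}, which is a group of agents with the same costs.

To simulate the game, the potential of one hub must determine that of the next, with little influence in the opposite direction. A link between hubs must therefore draw more load from its head than it releases at its tail. The difference has to be held, as excess load, by the agents inside the link, whom we call \emph{carriers}. Fairness up to $k$ items allows a carrier with a large item to hold excess load, but does not require her to. So we choose the large items to form a packing instance that encodes the game. If the carriers hold little excess load, a cheapest assignment solves that instance. Otherwise the link works as intended.

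\subsection{The packing instance}

\begin{lemma}\label{lem:packing}
There is a constant $\gamma\in(0,1]$, with $1/\gamma$ an integer, for which the following holds. Given a game, one can construct in polynomial time a set of $r$ machines and a set of jobs of sizes $1$ and $2$ with total size $2r$, each job having a set of admissible machines, such that:
\begin{itemize}
\item if Max wins, the jobs can be placed on admissible machines so that each machine has load $2$;
\item if Min wins, every placement of all jobs on admissible machines has loads $z_1,\dots,z_r$ with $\sum_b\max(z_b,2)\ge(2+\gamma)r$.
\end{itemize}
\end{lemma}

\begin{proof}
An instance of three-dimensional matching has disjoint sets $A_1,A_2,A_3$ of size $t$ and a family of $r$ triples in $A_1\times A_2\times A_3$. Petrank \cite{Pet94} proved that there are constants $d$ and $\beta>0$ for which the following is NP-hard: given an instance in which each element lies in at least one and at most $d$ triples, distinguish the case in which there are $t$ disjoint triples from the case in which there are at most $(1-\beta)t$. Since \MPG{} is in NP, we can map the game to such an instance, with the first case occurring exactly when Max wins. Note that $r\le dt$.

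The machines are the triples. Each element of $A_2\cup A_3$ gives one job of size $1$. An element of $A_1$ that lies in $h$ triples gives $h-1$ jobs of size $2$. A job is admissible on the triples containing its element. The total size is $2t+2(r-t)=2r$. If there are $t$ disjoint triples, we put the small jobs on them and one large job on each other machine.

Conversely, take any placement. Call an element of $A_1$ \emph{full} if all its machines have load at least $2$. One machine of a full element has no large job, so it has both of its small jobs. Choosing one such machine per full element gives disjoint triples. So if Min wins, at least $\beta t$ elements of $A_1$ are not full, and at least $\beta t\ge\beta r/d$ machines have load at most $1$. Hence $\sum_b\max(z_b,2)\ge 2r+\beta r/d$. Take $\gamma=1/\lceil d/\beta\rceil$.
\end{proof}

\subsection{The allocation instance}

Fix a game and its packing instance. Put
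\[
q=2000k^2/\gamma,\qquad \theta=\frac{\gamma}{1000q}=\frac{\kappa}{k^2},\quad\text{where }\kappa=\frac{\gamma^2}{2\cdot10^6}.
\]
Let $\mu_1=q$ and $\mu_{j+1}=\lfloor(1+\gamma/8)\mu_j\rfloor$. Put $R_j=r\mu_j$ for $j\ge1$, and $R_0=R_1$. Let $\ell$ be the least index with $R_\ell\ge5|E|R_1$. Since $\mu_j\ge16/\gamma$, we have $\mu_{j+1}\ge(1+\gamma/16)\mu_j$. Thus $\ell=O(\log|E|)$ and $R_\ell\le6|E|R_1$.

\paragraph{Agents.}
For each vertex $v\in X$ there are hubs $H_{v,0},\dots,H_{v,\ell}$. The hub $H_{v,j}$ has $\lceil100kR_j/q\rceil$ agents. Since $R_j\ge q$,
\begin{equation}\label{eq:hubsize}
100kR_j/q\le|H_{v,j}|\le101kR_j/q .
\end{equation}
For $1\le j\le\ell$ there is a \emph{link} $(v,j)$ with \emph{tail} $H_{v,j-1}$ and \emph{head} $H_{v,j}$. It consists of $\mu_j$ \emph{blocks}. A block has $r$ new agents, its carriers, one for each machine. So the link has $R_j$ carriers. Let $W$ be the total number of carriers. There is one more hub $H_*$, with $800W/\gamma$ agents. This determines the number $n$ of agents. We put
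\[
\delta=20kn^2,\qquad B=100\delta/\gamma,\qquad Q=qB .
\]
The average load will be $Q$, and $\delta=\gamma B/100$ will bound the errors in loads.

\paragraph{Weights.}
Let $\Delta=2B\ell$, and define
\[
\hat w(e)=(\Delta+1)\big(2|X|\,w(e)+1\big),\qquad M=\Delta+\max_{e\in E}|\hat w(e)|,\qquad K=2|X|M+1 .
\]
Every simple cycle $\Gamma$ of the game has at most $|X|$ arcs, so
\begin{equation}\label{eq:cycles}
w(\Gamma)\ge0\ \Longrightarrow\ \hat w(\Gamma)>\Delta|\Gamma|,\qquad\qquad
w(\Gamma)<0\ \Longrightarrow\ \hat w(\Gamma)<-\Delta|\Gamma| .
\end{equation}

\paragraph{Items.}
The items of $G$ are listed below. Each has some \emph{permitted} holders, whose costs are shown in parentheses. A hub in the last column stands for all its members. All items except the carriers' personal items also have a \emph{home} hub. ``Tail'' and ``head'' refer to the link that contains the carrier or block.
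\begin{center}\small
\begin{tabular}{llll}
\toprule
Items & Number & Home & Permitted holders (cost)\\
\midrule
personal item of hub member $i$ & $1$ & her hub & $i$ $(0)$\\
personal items of carrier $b$ & $Q-2B-\delta$ & none & $b$ $(0)$\\
input items of carrier $b$ & $2B+3\delta$ & tail & tail $(0)$, $b$ $(0)$\\
output items of carrier $b$ & $(2k+3)B$ & head & head $(0)$, $b$ $(1)$\\
job items of a block & one per job & head & head $(0)$, admissible carriers\\
&&& of the block $(0)$\\
arc items of $e=(v,v')\in E$ & $10BR_1$ & $H_{v',\ell}$ & $H_{v',\ell}$ $(\max(-\hat w(e),0))$,\\
&&& $H_{v,0}$ $(\max(\hat w(e),0))$\\
tokens of hub $H$ & see below & $H$ & $H$ $(0)$, every other hub $(K)$\\
\bottomrule
\end{tabular}
\end{center}
A job of size $1$ or $2$ gives a job item of size $B$ or $2B$, respectively. All other items are unit items. Each hub has an \emph{offset}:
\[
\tau(H_{v,0})=\begin{cases}-15BR_1&\text{if $v$ belongs to Max},\\-5BR_1&\text{if $v$ belongs to Min},\end{cases}
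\qquad
\tau(H_{v,j})=(2+\gamma/2)BR_j\quad(j\ge1),
\]
and $\tau(H_*)=(2B+\delta)W-\sum_{H\ne H_*}\tau(H)$. These are integers. We choose the number of tokens of $H$ so that the items with home $H$ have total size $|H|Q+\tau(H)$. By the choice of $\tau(H_*)$, this gives $s(G)=nQ$.

We record two estimates. The input items of link $(v,1)$ have total size at most $3BR_1$. For $j\ge 1$, the input items and arc items with home $H_{v,j}$ have total size at most
\begin{equation}\label{eq:outcap}
(2+0.3\gamma)BR_j .
\end{equation}
Indeed, for $j<\ell$ their size is $(2B+3\delta)R_{j+1}\le(2+0.03\gamma)(1+\gamma/8)BR_j$, and for $j=\ell$ it is at most $10|E|BR_1\le2BR_\ell$.

It follows that the non-token items permitted to members of $H_{v,j}$ have total size at most $24kBR_j$. For $j=0$ the arc, input and personal items contribute at most $(20+3+1)BR_1$. For $j\ge1$ the output items, job items, input or arc items, and personal items contribute at most $((2k+3)+2+3+1)BR_j$. The only non-token items permitted in $H_*$ are personal. Since $|H_{v,j}|Q\ge100kBR_j$, every hub $H$ satisfies
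\begin{equation}\label{eq:room}
\text{the non-token items permitted in $H$ have total size at most } |H|Q/4 .
\end{equation}
Together with $\tau(H_{v,j})\ge-15BR_j$ and $\tau(H_*)\ge-BW$, this also shows that every hub has a positive number of tokens.

Let $C_0$ be the sum, over all items, of the largest cost of a permitted holder. Every holder who is not permitted has cost $C=C_0+1$. An assignment is \emph{legal} if every item has a permitted holder; its cost is then at most $C_0$.

We now add coins and define utilities as in Section~\ref{sec:cost}. The numbers $n$, $Q$ and $|G|\le nQ$ are polynomial in the input length, and so is $\log C$. Hence the instance is constructed in polynomial time, and its utilities are as claimed in Theorem~\ref{thm:main}.

For the rest of the proof, $p$ is an arbitrary allocation that is PE and $(1-\theta)$-EF$k$, and $a$ is its restriction to $G$.

\subsection{Consequences of fairness and efficiency}

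\begin{lemma}\label{lem:loads}
Every agent has load between $Q-\delta$ and $Q+\delta+2kB$, and holds at most $Q+\delta$ unit items.
\end{lemma}

\begin{proof}
Let $T\le Q$ be the smallest load, attained by agent $i$. Take any agent $j$, and let $O'\subseteq p(j)$ be the set given by fairness for the pair $i,j$. By \eqref{eq:size},
\[
s(p(j)\setminus O')\le\frac{T+2n^2}{1-\theta}+1\le T+2\theta Q+4n^2+1\le T+\delta/2 ,
\]
since $2\theta Q=\delta/5$ and $4n^2+1\le\delta/4$. The set $O'$ has at most $k\le\delta/4$ items, each of size at most $2B$. This proves both upper bounds.

All job items together have size $2BW$, and all other items have size at most $1$. Summing over $j$ therefore gives $nQ\le n(T+\delta/2+k)+2BW$. As $n\ge800W/\gamma$, we have $2BW/n\le\delta/4$. Hence $T\ge Q-\delta$.
\end{proof}

The load of a hub is the sum of its members' loads. By Lemma~\ref{lem:loads} it exceeds $|H|Q/2$. So by \eqref{eq:room}, the non-token items permitted in a hub amount to less than half of its load. This lets us treat a hub as a single holder.

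\begin{lemma}\label{lem:split}
Let $S$ be a set of items permitted in a hub $H$ that includes the personal items of its members. If $s(S)$ equals the load of $H$ in $a$, then $S$ can be divided legally among the members so that each gets her load in $a$. All such divisions have the same cost.
\end{lemma}

\begin{proof}
Give out the personal items. Then give out the job items one at a time, each to a member who still has room for it. If no member had room, each would be within $2B$ of her load, and hence more than half full. This is impossible, because only non-token items have been used. The remaining items are unit items and fill the remaining room exactly. The members have equal costs for all non-personal items.
\end{proof}

\begin{lemma}\label{lem:legal}
The assignment $a$ is legal and cheapest.
\end{lemma}

\begin{proof}
We first construct a legal assignment $a'$ with the same loads. By Lemma~\ref{lem:loads}, the load of a carrier exceeds the number of her personal items by an amount between $2B$ and $(2k+3)B$. Give her the personal items and that many of her output items. Give every remaining non-token item to its home. No hub exceeds its load, and the total remaining room equals the number of tokens. Fill the hubs with tokens and apply Lemma~\ref{lem:split}.

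Suppose that in $a$ some agent $i$ holds a unit item that is not permitted to her. In the notation of Lemma~\ref{lem:coins}, we have $i\in U$ and
\[
d_i\ge C-c_i(a'(i))>\sum_{j\ne i}c_j(a'(j))\ge\sum_{j\in N}\max(-d_j,0),
\]
which contradicts that lemma. So all unit items have permitted holders. In particular, every agent holds her personal items. Hence $U=N$, and $a$ is cheapest by Lemma~\ref{lem:coins}. Its cost is then at most that of $a'$, which is less than $C$. Thus $a$ is legal.
\end{proof}

Lemmas~\ref{lem:loads}--\ref{lem:legal} have three consequences that we use below.

\textbf{Observation 1.} The cost of $a$ cannot be lowered by a legal transfer of non-personal items that preserves the load of each hub and each carrier.

\textbf{Observation 2.} The non-personal items held by a carrier have total size between $2B$ and $(2k+3)B$, and at most $2B+2\delta$ of them are unit items. Hence at least one of her input items is held by the tail, and at least $2B$ of her output items are held by the head.

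\textbf{Observation 3.} Every hub holds at least one token.

\subsection{Finding the winner from a lean block}

Call a block \emph{lean} if its carriers hold no input items, and the output and job items they hold have total size less than $(2+\gamma)rB$.

\begin{lemma}\label{lem:lean}
If a block is lean, then Max wins if and only if all job items of this block are held by its carriers.
\end{lemma}

\begin{proof}
Let $y_b$ be the total size of the output and job items held by carrier $b$ of the block. By Observation 2, $2B\le y_b\le(2k+3)B$. Let $J\le 2rB$ be the total size of the job items held by these carriers. The output and job items of the block contribute exactly $\sum_by_b-J$ to the cost of $a$.

Suppose that Max wins. By Lemma~\ref{lem:packing}, we can give each carrier $b$ job items of total size $2B$, together with $y_b-2B$ of her output items. The remaining output items go to the head. This preserves the loads of all carriers and hubs, and the contribution to the cost becomes $\sum_by_b-2rB$. By Observation 1, $J=2rB$.

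Suppose that Min wins and $J=2rB$. Let $z_bB$ be the total size of the job items of $b$. By Lemma~\ref{lem:packing}, $\sum_by_b\ge B\sum_b\max(z_b,2)\ge(2+\gamma)rB$. So the block is not lean, a contradiction.
\end{proof}

\subsection{Finding the winner when no block is lean}

For a link $(v,j)$, let $Z_{v,j}$ be the number of input items held by its carriers. Let $Y_{v,j}$ be the total size of the output and job items they hold. In this subsection we assume that no block is lean, so
\begin{equation}\label{eq:gain}
Z_{v,j}=0\quad\Longrightarrow\quad Y_{v,j}\ge(2+\gamma)BR_j .
\end{equation}

We define a directed multigraph on the hubs, the \emph{exchange graph}. An edge $H\to H'$ of length $\lambda$ represents a legal move that lowers the load of $H$ by $1$, raises the load of $H'$ by $1$, preserves all other hub and carrier loads, and raises the cost by at most $\lambda$. There are three kinds of edges.
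\begin{enumerate}
\item[(i)] Suppose $H$ holds a token or arc item that is also permitted in $H'\ne H$. There is an edge $H\to H'$ whose length is the cost of this item in $H'$ minus its cost in $H$. The move transfers the item.
\item[(ii)] If $Z_{v,j}>0$, there is an edge of length $1$ from the head of link $(v,j)$ to its tail. A carrier returns an input item to the tail and takes one of her output items from the head.
\item[(iii)] If $Y_{v,j}>0$, there is an edge of length $2B$ from the tail to the head. A carrier returns an output or job item, of some size $\sigma$, to the head. She takes $\sigma-1$ of her output items from the head and one of her input items from the tail.
\end{enumerate}
The items needed in (ii) and (iii) are available by Observation 2.

\begin{lemma}\label{lem:potential}
One can compute in polynomial time numbers $x(H)\in[0,K]$ such that $x(H')\le x(H)+\lambda$ for every edge $H\to H'$ of length $\lambda$. If a hub $H$ holds a token of another hub $H'$, then $x(H)=K$ and $x(H')=0$.
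\end{lemma}

\begin{proof}
Suppose that the exchange graph has a simple cycle of negative length. It does not use both edges (ii) and (iii) of the same link, since they form a cycle of positive length by themselves. Its moves therefore involve disjoint sets of items: moves of kind (i) take tokens or arc items from distinct hubs, and the other moves use items of distinct links. Performing all of them preserves the loads of all hubs and carriers and lowers the cost. This contradicts Observation 1.

By Observation 3, there is an edge of length at most $K$ from every hub to every other hub. Let $x$ be the shortest-path distances from one hub, shifted so that their minimum is $0$. They satisfy the edge inequalities and lie in $[0,K]$. If $H$ holds a token of $H'\neq H$, there is an edge $H\to H'$ of length $-K$, which gives the last claim.
\end{proof}

Let $\out(H)$ be the net outflow of non-token items from $H$. That is, it is the total size of the non-token items with home $H$, minus the total size of the non-token items held by $H$.

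\begin{lemma}\label{lem:balance}
Let $H=H_{v,j}$, where $0\le j\le\ell$. If $\out(H)\ge\tau(H)+\gamma BR_j/5$, then $x(H)=K$. If $\out(H)\le\tau(H)-\gamma BR_j/5$, then $x(H)=0$.
\end{lemma}

\begin{proof}
Let $t^+$ be the number of tokens of other hubs held by $H$, and $t^-$ the number of tokens of $H$ held by other hubs. The load of $H$ equals
\[
|H|Q+\tau(H)-\out(H)+t^+-t^- .
\]
By Lemma~\ref{lem:loads} and \eqref{eq:hubsize}, this load differs from $|H|Q$ by at most
\[
3kB|H|\le303k^2BR_j/q<\gamma BR_j/5 .
\]
So $t^+>0$ in the first case and $t^->0$ in the second. Now apply Lemma~\ref{lem:potential}.
\end{proof}

The next lemma shows that the potentials solve the max--min equations of the game, up to an error $\Delta$ and a truncation at $0$ and $K$. Write $x_v=x(H_{v,0})$ and $x'_v=x(H_{v,\ell})$. Let $F_v$ be the maximum of $x'_{v'}+\hat w(e)$ over the two arcs $e=(v,v')$ if $v$ belongs to Max, and the minimum if $v$ belongs to Min.

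\begin{lemma}\label{lem:equations}
For every vertex $v$:
\begin{enumerate}
\item[(a)] $|x'_v-x_v|\le\Delta$;
\item[(b)] if $x_v<F_v$ then $x_v=K$, and if $x_v>F_v$ then $x_v=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Consider a link $(v,j)$ with tail $H^-$ and head $H$. It suffices to show that $|x(H)-x(H^-)|\le2B$. Every non-token item permitted in $H$ has home $H$. So by \eqref{eq:outcap},
\[
Y_{v,j}\le\out(H)\le Y_{v,j}+(2+0.3\gamma)BR_j .
\]
Suppose that $x(H)<x(H^-)-1$. Then edge (ii) is absent, so $Z_{v,j}=0$. By \eqref{eq:gain}, $\out(H)\ge(2+\gamma)BR_j=\tau(H)+\gamma BR_j/2$. Lemma~\ref{lem:balance} gives $x(H)=K$, which contradicts $x(H^-)\le K$.

Suppose that $x(H)>x(H^-)+2B$. Then edge (iii) is absent, so $Y_{v,j}=0$. Hence $\out(H)\le(2+0.3\gamma)BR_j=\tau(H)-\gamma BR_j/5$. Lemma~\ref{lem:balance} gives $x(H)=0$, which contradicts $x(H^-)\ge0$.

(b) Let $H=H_{v,0}$ and consider an arc $e=(v,v')$. If $H$ holds an arc item of $e$, an edge of kind (i) gives $x_v\ge x'_{v'}+\hat w(e)$. If $H_{v',\ell}$ holds one, we get $x_v\le x'_{v'}+\hat w(e)$. Thus $H$ holds none of these $10BR_1$ items when $x_v<x'_{v'}+\hat w(e)$, and holds all of them when $x_v>x'_{v'}+\hat w(e)$.

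Let $I$ be the number of arc items held by $H$. Then $\out(H)=Z_{v,1}-I$, where $0\le Z_{v,1}\le3BR_1$. In multiples of $BR_1$ we obtain the following bounds.
\begin{center}
\begin{tabular}{c|c|c|c}
\hline
Owner of $v$ & $\tau(H)$ & if $x_v<F_v$ & if $x_v>F_v$\\
\hline
Max & $-15$ & $I\le10$, so $\out(H)\ge-10$ & $I=20$, so $\out(H)\le-17$\\
Min & $-5$ & $I=0$, so $\out(H)\ge0$ & $I\ge10$, so $\out(H)\le-7$\\
\hline
\end{tabular}
\end{center}
In each case $\out(H)$ differs from $\tau(H)$ by at least $2BR_1$ in the required direction. Since $R_0=R_1$, Lemma~\ref{lem:balance} completes the proof.
\end{proof}

\begin{lemma}\label{lem:winner}
If no block is lean, then Max wins if and only if $x_{v_0}>K/2$.
\end{lemma}

\begin{proof}
Suppose that Max wins, and fix a positional strategy of Max under which all reachable cycles have nonnegative weight. Walk from $v_0$, and stop on reaching a vertex $v$ with $x_v=K$. At a vertex of Max follow the strategy, and at a vertex of Min follow an arc attaining $F_v$. At every vertex that we leave, Lemma~\ref{lem:equations}(b) gives $x_v\ge F_v$. By part (a), each arc $e=(v,v')$ of the walk satisfies
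\[
x_v\ge x_{v'}+\hat w(e)-\Delta .
\]
If the walk closed a simple cycle $\Gamma$, summing these inequalities would give $\hat w(\Gamma)\le\Delta|\Gamma|$. Since $w(\Gamma)\ge0$, this contradicts \eqref{eq:cycles}. So the walk stops after fewer than $|X|$ steps, and $x_{v_0}\ge K-|X|M>K/2$.

Suppose that Min wins, and fix a positional strategy of Min under which all reachable cycles have negative weight. Now stop on reaching a vertex with $x_v=0$. Follow the strategy at vertices of Min, and an arc attaining $F_v$ at vertices of Max. At every vertex that we leave we have $x_v\le F_v$, so each arc of the walk satisfies
\[
x_v\le x_{v'}+\hat w(e)+\Delta .
\]
A simple cycle $\Gamma$ on the walk would have $\hat w(\Gamma)\ge-\Delta|\Gamma|$, again contradicting \eqref{eq:cycles}. So the walk stops after fewer than $|X|$ steps, and $x_{v_0}\le|X|M<K/2$.
\end{proof}

\subsection{Completing the reduction}

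\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given a game, construct the allocation instance and obtain any allocation that is PE and $(1-\kappa/k^2)$-EF$k$. If some block is lean, answer that Max wins exactly when the carriers of this block hold all its job items. Otherwise, build the exchange graph, compute the potentials, and answer that Max wins exactly when $x_{v_0}>K/2$. All steps take polynomial time. The answer is correct by Lemmas~\ref{lem:lean} and~\ref{lem:winner}.
\end{proof}

An EF1 allocation is also $(1-\kappa)$-EF1, so the theorem applies to the question raised in the introduction.

\begin{corollary}\label{cor:ef1}
If a PE and EF1 allocation can be computed in polynomial time for additive utilities, then mean-payoff games and parity games can be decided in polynomial time. The same conclusion holds if, for every fixed $\epsilon>0$, a PE and $(1-\epsilon)$-EF1 allocation can be computed in polynomial time.
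\end{corollary}

\begin{remark}\label{rem:eq}
Theorem~\ref{thm:main} and Corollary~\ref{cor:ef1} also hold with EQ$k$ and EQ1 in place of EF$k$ and EF1. Fairness is used only in the first inequality of the proof of Lemma~\ref{lem:loads}, and the bounds \eqref{eq:size} apply to $u_j$ as well as to $u_i$. Since all utilities are positive, a PE and EQ1 allocation exists in our instances \cite{FSVX19}.
\end{remark}

\begin{remark}
The hardness for EF$k$ also holds for normalized utilities, where $u_i(O)$ is the same for all agents. Multiplying an agent's utilities by a positive number affects neither PE nor $\alpha$-EF$k$.
\end{remark}

\section{Conclusions and Future Work}

We have shown that a polynomial-time algorithm for PE and EF1, or for PE and EQ1, would also solve mean-payoff games in polynomial time. The difficulty comes from exact efficiency. In our instances every allocation is within a factor $1+2^{-n}$ of the maximum utilitarian welfare, and the fairness requirement has constant slack.

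Our reduction leaves several questions open:
\begin{enumerate}
\item[(i)] The constant $\kappa$ is very small. Is there any constant $\alpha>0$ for which a PE and $\alpha$-EF1 allocation can be computed in polynomial time?
\item[(ii)] Our instances have many more items than agents. What is the complexity when the number of items is at most a constant times the number of agents?
\item[(iii)] Lemma~\ref{lem:coins} uses exchanges that benefit only some of the agents. Does the hardness extend to weak Pareto-efficiency, which excludes only changes that strictly benefit everyone?
\end{enumerate}

\end{document}
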